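\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Algebraic Knots and Mock Jacobi Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Habiro's cyclotomic series for the link of any irreducible plane curve singularity is a mock Jacobi form whose depth is the number of Puiseux pairs. Conversely, if a nontrivial knot has zero simplicial volume or is alternating, and its colored Jones polynomials are values of a mock Jacobi form of any depth, then it is such a link. For all torus knots we give the completion and its transformation under the full modular group.
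\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Several of the first examples of quantum modular forms~\cite{Za10} come from knot theory. The simplest is the Kontsevich--Zagier series $F(q)=\sum_{n\ge0}(q)_n$~\cite{Za01}, where $(a)_n=\prod_{j=0}^{n-1}(1-aq^j)$. It makes sense only at roots of unity, where it is essentially the Kashaev invariant of the trefoil. Bryson, Ono, Pitman and Rhoades~\cite{BOPR} found that at these points $F(q^{-1})$ is the value at $x=1$ of
\[
\sum_{n\ge0}q^{n+1}(xq)_n(q/x)_n ,
\]
a series which converges for $|q|<1$ and has mock modular behavior there~\cite{ARZ}.

Hikami and Lovejoy~\cite{HL} traced this duality to Habiro's expansion~\cite{Ha} of the colored Jones polynomial,
\begin{equation}\label{cyc}
J_N(K;q)=\sum_{n\ge0}C_n(K;q)\,(q^{1+N})_n(q^{1-N})_n,\qquad C_n(K;q)\in\Z[q^{\pm1}].
\end{equation}
We take $J_N=1$ for the unknot and $J_2=q+q^3-q^4$ for the positive trefoil $T(2,3)$, which is the mirror of the convention in~\cite{HL}. We also put
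\[
\{N\}=q^{N/2}-q^{-N/2},\qquad \J_K(N)=\{N\}\,J_N(K;q),
\]
and extend $\J_K$ to an odd function on $\Z$.

\begin{definition}
The Habiro series of a knot $K$ is
\[
U_K(x;q)=\sum_{n\ge0}C_n(K;q)\,(xq)_n(q/x)_n .
\]
\end{definition}

At $x=1$ and $q=e^{2\pi i/N}$ the series terminates and gives the Kashaev invariant. Hikami and Lovejoy computed it for $T(2,2t+1)$, placed it in a vector of series $U_t^{(m)}$, and asked for the modular transformation of that vector. Mortenson and Zwegers~\cite{MZ} later expressed the $U_t^{(m)}$ through Appell and theta functions, showing that they are mixed mock modular. We are not aware of such a result for the Habiro series of any other knot.

The underlying question is which knots have a modular Habiro series. We shall see that the answer comes from singularity theory. A nontrivial \emph{iterated torus knot} $K=K_k$ is obtained from the unknot $K_0$ by letting $K_i$ be the $(p_i,r_i)$-cable of $K_{i-1}$. Here $p_i\ge2$ is the winding number, $\gcd(p_i,r_i)=1$ and $|r_1|\ge2$. Put
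\[
W_i=p_{i+1}\cdots p_k,\qquad P_i=p_ir_iW_i^2,\qquad
\kappa=\sum_{i=1}^k\frac{r_i(p_i^2-1)}{4p_i}-\frac{p_1}{4r_1},
\]
with $P_0=0$. The \emph{algebraic knots}, that is, the links of irreducible plane curve singularities, are exactly the iterated torus knots with
\begin{equation}\label{alg}
0<P_1<P_2<\dots<P_k ,
\end{equation}
and then $k$ is the number of Puiseux pairs~\cite[Appendix to Ch.~I]{EN}.

Write $\e(w)=e^{2\pi iw}$, $q=\e(\tau)$ and $x=\e(z)$. Mock Jacobi forms of higher depth, which are always allowed to be mixed, are defined in Section~2.

\begin{theorem}\label{main}
Let $K$ be an algebraic knot with $k$ Puiseux pairs. Then $U_K(x;q)$ converges for $0<|q|<1$ and $x\neq0$, and
\[
\Phi_K(z,\tau)=q^{\kappa}\,(x^{1/2}-x^{-1/2})\,U_K(x;q)
\]
is a mock Jacobi form of weight $k/2$, index $-p_kr_k/4$ and depth exactly $k$.
\end{theorem}

\begin{cor}\label{roots}
For such a knot and any root of unity $x$, the series $q^\kappa U_K(x;q)$ is a mixed mock modular form of depth at most $k$. Its weight is $k/2$ if $x\ne1$, and $k/2+1$ if $x=1$.
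\end{cor}

There is a converse, and it does not depend on Habiro's way of interpolating the colored Jones polynomials. Say that $\phi(z,\tau)$ \emph{interpolates} $K$ if there is a rational number $b$ such that $\phi$ is regular at $z=N\tau$, with value $q^b\J_K(N)$, for all $\tau$ and all $N\ge1$. For example, $\Phi_K$ interpolates $K$.

\begin{theorem}\label{converse}
Let $K$ be a nontrivial knot which is interpolated by a mock Jacobi form of some weight, index and depth.
\begin{enumerate}
\item[(a)] Every root of the Alexander polynomial of $K$ is a root of unity.
\item[(b)] The sum of the absolute values of the coefficients of $J_N(K;q)$ grows at most polynomially in $N$.
\item[(c)] If $K$ has zero simplicial volume or is alternating, then $K$ is algebraic.
\end{enumerate}
\end{theorem}

So among nontrivial knots of zero volume, and among nontrivial alternating knots, mock modularity is equivalent to being algebraic. By~(b), no hyperbolic knot which satisfies the volume conjecture~\cite{Ka} is interpolated by a mock Jacobi form.

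For torus knots we can be completely explicit. Theorem~\ref{torus} places $\Phi_{T(p,r)}$ in a vector whose completion transforms under $\mathrm{SL}_2(\Z)$ by the $S$-matrix of the $(p,r)$ Virasoro minimal model. The case $p=2$ is the transformation formula asked for in~\cite{HL}.

Two neighboring lines of work should be mentioned. For closed $3$-manifolds, false theta functions of higher depth arise from plumbings~\cite{BMM}, and regularized mock theta functions have been attached to Brieskorn spheres~\cite{CCKPS}. For knots, a resummation of divergent Habiro series is proposed in~\cite{KMM}.

Section~2 introduces mock Jacobi forms and their difference equations. In Section~3 we write $\Phi_K$ as a sum over lattice points in a cone. The inequalities~\eqref{alg} say that the lattice is Lorentzian, and in Section~4 we use this to construct the completion. Section~5 treats the vector-valued case. Section~6 contains the proofs of Theorem~\ref{converse} and of the lower bound for the depth. Some remarks and examples follow.

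\section{Mock Jacobi Forms of Higher Depth}

We use a Jacobi version of the recursive definition of Zagier and Zwegers, for which see~\cite{BKMN}. Put $y_0=\im\tau$, $\sgn0=0$, $\eta=q^{1/24}(q)_\infty$ and
\[
\vartheta(z,\tau)=q^{1/8}(x^{1/2}-x^{-1/2})(q)_\infty(xq)_\infty(q/x)_\infty,\qquad
E(s)=2\int_0^se^{-\pi t^2}dt .
\]
Completions are non-holomorphic through $\im\tau$ and $\im z/\im\tau$. We treat these as independent real variables $y$ and $\alpha$, and work on
\[
\Omega=\{(z,\tau,y,\alpha):\ y_0>0,\ y>y_0/2\}.
\]
The \emph{diagonal} is the subset where $y=y_0$ and $\alpha=\im z/y_0$.

A function $\chi$ on a rational vector space is \emph{periodic} if it is supported on a lattice and invariant under a lattice of full rank. For periodic $\chi$ on $\Q$ and $a,c\in\Q$ with $a>0$, the series
\begin{equation}\label{R}
R=\sum_n\chi(n)\Bigl(E\bigl(2\sqrt{ay}\,(n+c\alpha)\bigr)-\sgn n\Bigr)q^{-an^2}x^{-2acn}
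\end{equation}
converges on $\Omega$. We call it an \emph{$R$-function of index $-ac^2$}. On the diagonal these are the correction terms of Zwegers~\cite{Zw}.

\begin{definition}\label{def}
A completed form of weight $w\in\frac12\Z$, index $m\in\Q$ and depth at most $d$ is a function $\widehat\phi$ with the following properties, for some even $L>0$.
\begin{enumerate}
\item[(i)] $\vartheta(Lz,\tau)^L\widehat\phi$ is real analytic on $\Omega$ and holomorphic in $(z,\tau)$.
\item[(ii)] On the diagonal, $\widehat\phi$ transforms like a Jacobi form of weight $w$ and index $m$ under $\Gamma(L)$, with a multiplier of finite order, and
\[
\widehat\phi(z+L,\tau)=\widehat\phi(z,\tau),\qquad
\widehat\phi(z+L\tau,\tau)=q^{-mL^2}x^{-2mL}\widehat\phi(z,\tau).
\]
\item[(iii)] The differential of $\widehat\phi$ in $(y,\alpha)$ is a finite sum
\[
d\widehat\phi=\sum_j\widehat\phi_j\,dR_j ,
\]
where $R_j$ is an $R$-function, of index $-\mu_j$ say, and $\widehat\phi_j$ is a completed form of weight $w-\frac12$, index $m+\mu_j$ and depth at most $d-1$. For $d=0$ the sum is empty.
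\end{enumerate}
The function $\phi(z,\tau)=\lim_{y\to\infty}\widehat\phi(z,\tau,y,0)$ is called a mock Jacobi form. Its depth is the least possible $d$.
\end{definition}

The limit exists by induction, because $\partial_yR$ decays exponentially at $\alpha=0$. For $d=1$ we recover the usual shape $\widehat\phi=\phi+\sum\phi_jR_j$ with meromorphic Jacobi forms $\phi_j$. As for Appell functions, $\phi$ itself need not obey the elliptic law. We call the $\widehat\phi_j$, the forms occurring in their differentials, and so on, the \emph{descendants} of $\widehat\phi$.

Let $\mathcal P$ be the ring of finite complex linear combinations of the monomials $q^bx^c$ with $b,c\in\Q$.

\begin{lemma}\label{diff}
Let $\phi$ be a mock Jacobi form of depth at most $d$. There are an even $L>0$, meromorphic functions $\phi_1=\phi,\phi_2,\dots,\phi_n$, numbers $m_i\in\Q$ and integers $0\le d_i\le d$ such that the shift $\sigma:z\mapsto z+L\tau$ satisfies
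\begin{equation}\label{tri}
\sigma\phi_i=q^{-m_iL^2}x^{-2m_iL}\phi_i+\sum_jg_{ij}\phi_j ,
\end{equation}
where $g_{ij}\in\mathcal P$ vanishes unless $m_j>m_i$ and $d_j<d_i$. Consequently
\begin{equation}\label{binom}
D_r\cdots D_1\phi=0,\qquad D_j=\sigma-q^{b_j}x^{c_j},
\end{equation}
for some rational numbers $b_j$ and $c_1\ge\dots\ge c_r$.
\end{lemma}

\begin{proof}
Collect $\widehat\phi$ and its descendants in a column vector $\widehat F$. Let $m_i$ and $d_i$ be their indices and depth bounds, and choose a common $L$. The diagonal is given by $\tau-2iy=\bar\tau$ and $z-2iy\alpha=\bar z$, so it is a set of uniqueness for functions as in~(i). The elliptic law therefore extends to
\begin{equation}\label{ell}
\widehat F(z+L\tau,\tau,y,\alpha+L)=\operatorname{diag}\bigl(q^{-m_iL^2}x^{-2m_iL}\bigr)\widehat F(z,\tau,y,\alpha).
\end{equation}

An $R$-function of index $0$ does not depend on $\alpha$. Hence $\partial_\alpha\widehat F=\Xi\widehat F$, where $\Xi_{ij}$ vanishes unless $m_j>m_i$ and $d_j<d_i$. It follows that $\widehat F|_{\alpha=L}=G_y\widehat F|_{\alpha=0}$, where $G_y-1$ has the same pattern of zeros. Its entries are finite sums of iterated integrals over $[0,L]$ of functions $\partial_\alpha R$.

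In $\partial_\alpha R$, the terms for which $n+c\alpha$ has no zero on $[0,L]$ have total $L^1$-norm tending to $0$ as $y\to\infty$. Each of the finitely many other terms is a monomial in $q$ and $x$ times a function of $(y,\alpha)$ of bounded $L^1$-norm. Along some sequence $y\to\infty$ the iterated integrals of these latter functions converge, so $G_y$ tends to a matrix $G$ over $\mathcal P$. Let $y\to\infty$ in~\eqref{ell} at $\alpha=0$, and invert the unipotent matrix $\sigma G$. This gives~\eqref{tri}.

For~\eqref{binom}, order the $\phi_i$ by increasing index. Consider an expression $\sum_{j\ge i}f_j\phi_j$ with $f_j\in\mathcal P$. If $x^a$ occurs in $f_i$, then applying $\sigma-q^{aL-m_iL^2}x^{-2m_iL}$ gives an expression of the same kind with fewer powers of $x$ in $f_i$. Starting from $\phi$, we eliminate the $\phi_i$ in turn.
\end{proof}

\section{The Colored Jones Polynomial for Algebraic Knots}

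If $K$ is the $(p,r)$-cable of $K'$, the cabling formula~\cite{Mo,vdV} reads
\begin{equation}\label{cable}
\J_K(N)=q^{pr(N^2-1)/4}\sum_{\substack{|j|<N\\ j\equiv N-1\ (2)}}q^{-rj(pj+2)/4}\,\J_{K'}(pj+1)\qquad(N\ge0).
\end{equation}
Comparing the sums for $N=n\pm1$ gives
\begin{multline}\label{rec}
q^{-prn/2}\J_K(n+1)-q^{prn/2}\J_K(n-1)\\
=q^{-rn/2}\J_{K'}(pn+1)-q^{rn/2}\J_{K'}(pn-1).
\end{multline}
For torus knots this is Hikami's difference equation~\cite{Hi}.

Now let $K$ be an iterated torus knot with all $r_i>0$. For $t=(t_0,\dots,t_k)\in\Q^{k+1}$ put
\[
Q_0(t)=\sum_{i=1}^k\frac{P_i}4\,(t_i^2-t_{i-1}^2),\qquad
A(t)=\prod_{i=1}^k\frac{\sgn(t_i+t_{i-1})+\sgn(t_i-t_{i-1})}2 .
\]
Let $\chi_0(t)$ be the sum of those $\epsilon=\pm1$ for which the numbers
\[
n_0=W_0t_0+\epsilon p_1/r_1,\qquad n_i=W_it_i\quad(1\le i\le k)
\]
are integers satisfying $n_{i-1}\equiv p_i(n_i-1)+1\pmod{2p_i}$ for all $i$. This is a periodic function.

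\begin{prop}\label{lattice}
For all $N\in\Z$ we have
\[
q^\kappa\J_K(N)=\sum_{t_k=N}\chi_0(t)A(t)\,q^{Q_0(t)} .
\]
The function $\chi_0$ is invariant under translation by each vector $(\pm1,\dots,\pm1)$. On its support, $t_i\ne\pm t_{i-1}$ and $Q_0(t)\equiv\kappa+t_k/2\pmod 1$.
\end{prop}

\begin{proof}
Put $n=pj+1$ in~\eqref{cable}. The sum is then over $n\equiv p(N-1)+1\pmod{2p}$ with $|n|<pN$, and the exponent of $q$ is
\begin{equation}\label{expo}
\frac r{4p}(p^2N^2-n^2)-\frac{r(p^2-1)}{4p}.
\end{equation}
The congruence forces $|pN\pm n|\ge p-1$. So the range can be imposed by the factor $\frac12(\sgn(pN+n)+\sgn(pN-n))$, and the formula then holds for negative $N$ too. We iterate, and complete the square in $n_0$ using $\J_{K_0}(n_0)=\sum_\epsilon\epsilon q^{\epsilon n_0/2}$. This shifts $n_0$ by $p_1/r_1<p_1-1$, so no sign changes or vanishes. This proves the formula and the inequalities $t_i\neq\pm t_{i-1}$.

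The stated translations change $n_{i-1}-p_in_i$ by $0$ or $\pm2W_{i-1}$, which are multiples of $2p_i$. Finally, $N^2-1-j^2\equiv2j\pmod4$ and $(p-1)(r-1)$ is even. Hence~\eqref{expo} is congruent modulo $1$ to $r(p-1)j/2$, and so to $(N-n)/2$. Adding these congruences gives the last claim.
\end{proof}

The next step is the Bailey pair argument of Hikami and Lovejoy.

\begin{lemma}\label{appell}
Fix $\tau$, and let $Y(N)$ be an odd sequence of polynomial growth. Define $C_n$ by~\eqref{cyc} with $J_N=Y(N)/\{N\}$. Then $C_n=O(|q|^n)$ and
\[
(x^{1/2}-x^{-1/2})\sum_{n\ge0}C_n(xq)_n(q/x)_n
=\frac{\vartheta}{\eta^3}\sum_{N\in\Z}\frac{(-1)^Nq^{N^2/2}\,Y(N)}{1-xq^N}.
\]
\end{lemma}

\begin{proof}
By~\cite[\S2]{HL}, the sequences
\[
\alpha_n=\frac{(1-q^{n+1})(1-q^{2n+2})}{(1-q)(1-q^2)}(-1)^nq^{n(n-1)/2}J_{n+1},\qquad\beta_n=q^{-n}C_n
\]
form a Bailey pair relative to $q^2$, that is, $\beta_n=\sum_{j\le n}\alpha_j/((q)_{n-j}(q^3)_{n+j})$. In particular $\beta_n$ is bounded. The limiting form of Bailey's lemma~\cite{An}, with parameters $xq$ and $q/x$, gives
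\begin{multline*}
\sum_{n\ge0}C_n(xq)_n(q/x)_n\\
=\frac{(xq)_\infty(q/x)_\infty}{(q)_\infty^2}\sum_{N\ge1}\frac{(-1)^Nq^{N^2/2}\,Y(N)\,(1-q^{2N})}{(1-xq^N)(1-q^N/x)} .
\end{multline*}
It remains to use $\frac{1-q^{2N}}{(1-xq^N)(1-q^N/x)}=\frac1{1-xq^N}-\frac1{1-xq^{-N}}$.
\end{proof}

On the support of $A$ we have $|t_0|\le\dots\le|t_k|$, and so $Q_0\ge0$. Thus $q^\kappa\J_K(N)=O(N^k)$. The Habiro series therefore converges, and
\begin{equation}\label{PhiK}
\Phi_K=\frac{\vartheta}{\eta^3}\sum_{N\in\Z}\frac{(-1)^Nq^{N^2/2+\kappa}\,\J_K(N)}{1-xq^N}.
\end{equation}

\section{Lorentzian Theta Series}

We complete~\eqref{PhiK} with the generalized error functions of~\cite{ABMP,Na}. Cubical cones like the ones below are treated in~\cite{Na,FK}, and cones with null edges in~\cite{GMN,CM}. We prove the estimates that we need, since they must hold off the diagonal and uniformly as an edge becomes null.

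\subsection{Compact cones}
Let $(V,Q)$ be a quadratic space of signature $(1,n)$ defined over $\Q$. Write $Q(v)=\frac12B(v,v)$, let $B^*$ be the dual form, and let $\pi_H$ denote orthogonal projection onto $H$. For linear forms $\lambda_1,\dots,\lambda_r$ with negative semidefinite Gram matrix, put
\[
E_y(\lambda_1,\dots,\lambda_r;v)=\mathbb E\prod_{i=1}^r\sgn\bigl(\lambda_i(v)+X_i\bigr),
\]
where $X$ is a centered Gaussian vector with covariance matrix $-B^*(\lambda_i,\lambda_j)/4\pi y$. This depends only on $\sqrt y\,v$.

Suppose that the Gram matrix is negative definite, and let $H_j=\ker\lambda_j$. Conditioning on $X_j=-\lambda_j(v)$ shows that the differential in $(y,v)$ is
\begin{equation}\label{grad}
dE_y(\lambda_1,\dots,\lambda_r;v)=\sum_jE_y\bigl((\lambda_i|_{H_j})_{i\ne j};\pi_{H_j}v\bigr)\,dE_y(\lambda_j;v).
\end{equation}
Here $E_y(\lambda_j;v)=\sgn\lambda_j(v)\,E\bigl(2\sqrt{y|Q(v-\pi_{H_j}v)|}\bigr)$. Also, the heat equation in the variable $1/y$ says that $E_1$ is annihilated by Vign\'eras' operator $\sum_av_a\partial_a-B^*(\partial,\partial)/4\pi$.

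A \emph{box} is a family of rational linear forms $\lambda_i^\pm$, $1\le i\le n$, such that $Q$ is positive at every nonzero point of the cone
\[
\mathcal C=\{v:\ \lambda_i^+(v)\lambda_i^-(v)\ge0\text{ for all }i\}.
\]
For each choice of signs, the common kernel of $\lambda_1^{\epsilon_1},\dots,\lambda_n^{\epsilon_n}$ lies in $\mathcal C$. It is therefore a positive line, and these forms have negative definite Gram matrix. We put
\[
\Psi_y(v)=2^{-n}\sum_\epsilon E_y(\lambda_1^{\epsilon_1},\dots,\lambda_n^{\epsilon_n};v).
\]
The $2n$ hyperplanes $H=\ker\lambda_H$, where $\lambda_H=\lambda_j^\pm$, are the \emph{walls}. On a wall the other pairs form a box, with cone $\mathcal C\cap H$ and kernel $\Psi^H_y$. By~\eqref{grad},
\begin{equation}\label{dPsi}
d\Psi_y(v)=\frac12\sum_H\Psi_y^H(\pi_Hv)\,dE_y(\lambda_H;v).
\end{equation}
For a positive line $\ell$, let $Q_\ell(v)=Q(\pi_\ell v)-Q(v-\pi_\ell v)$. This form is positive definite.

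\begin{lemma}\label{bound}
Let $y\ge y_1>y_0/2$ and $c=2\pi\min(y_0,2y_1-y_0)$. Then
\[
|\Psi_y(v)|\,e^{-2\pi y_0Q(v)}\le\gamma_n\exp\Bigl(-c\min_{\ell\subset\mathcal C}Q_\ell(v)\Bigr),
\]
where $\gamma_n$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $\delta(v)=\min_{\ell\subset\mathcal C}|Q(v-\pi_\ell v)|$. It suffices to show that $|\Psi_y(v)|\le\gamma_ne^{-4\pi y\delta(v)}$, which is trivial for $n=0$.

The limit $\Psi_\infty(v)$ exists and has modulus at most $1$. If $\lambda_i^+(v)\lambda_i^-(v)<0$, the terms with $\epsilon_i=\pm$ cancel in the limit. So $\Psi_\infty$ is supported on $\mathcal C$, where $\delta=0$. For a wall $H$ we have
\[
\delta(v)\le\delta_H(\pi_Hv)+|Q(v-\pi_Hv)|,
\]
and the total variation of $E_{y'}(\lambda_H;v)$ over $y'\ge y$ is at most $e^{-4\pi y|Q(v-\pi_Hv)|}$. Integrating~\eqref{dPsi} from $y$ to $\infty$ gives the bound by induction, with $\gamma_n=1+n\gamma_{n-1}$.
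\end{proof}

For rational $\xi\in V$ and periodic $\chi$, define on $\Omega$ the series
\begin{equation}\label{boxtheta}
\theta_\chi=\sum_v\chi(v)\,\Psi_y(v+\alpha\xi)\,q^{Q(v)}x^{B(\xi,v)} .
\end{equation}
By Lemma~\ref{bound} and repeated use of~\eqref{dPsi}, $\Psi_1e^{-2\pi Q}$ is a Schwartz function. Since $\Psi_1$ is annihilated by Vign\'eras' operator, her theorem~\cite{Vi}, in the form given in~\cite[Theorem~2.1]{ABMP}, applies. It says the following. Regard $\chi$ as a function on $\Lambda^*/\Lambda$ for an even lattice $\Lambda$, and put
\[
\chi^\vee(w)=|\Lambda^*/\Lambda|^{-1/2}\sum_{v\in\Lambda^*/\Lambda}\chi(v)\,\e(-B(v,w)).
\]
Then on the diagonal $\theta_\chi(z,\tau+1)=\theta_{\chi\e(Q)}(z,\tau)$ and
\begin{equation}\label{S}
\theta_\chi(z/\tau,-1/\tau)=i^n(-i\tau)^{(n+1)/2}\,\e\bigl(Q(\xi)z^2/\tau\bigr)\,\theta_{\chi^\vee}(z,\tau).
\end{equation}
This is the Weil representation, so $\theta_\chi$ transforms into itself under a congruence subgroup. The elliptic law follows by shifting $v$.

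\begin{prop}\label{compact}
The series $\theta_\chi$ is a completed form of weight $(n+1)/2$, index $Q(\xi)$ and depth at most $n$.
\end{prop}

\begin{proof}
We have just checked~(ii). For a wall $H$, take a rational normal vector $\omega$ with $\lambda_H(\omega)>0$. Write
\[
Q(\omega)=-a,\qquad\xi=c\,\omega+\pi_H\xi,\qquad v=s\omega+h\quad(h\in H).
\]
Then $E_y(\lambda_H;v+\alpha\xi)=E(2\sqrt{ay}(s+c\alpha))$ and
\[
q^{Q(v)}x^{B(\xi,v)}=q^{-as^2}x^{-2acs}\cdot q^{Q(h)}x^{B(\pi_H\xi,h)} .
\]
The function $h\mapsto\chi(s\omega+h)$ is periodic, and it depends periodically on $s$. So the contribution of $H$ to $d\theta_\chi$ is a finite sum of terms $\theta'\,dR$, where $R$ is as in~\eqref{R} and $\theta'$ is a series~\eqref{boxtheta} on $H$. This proves~(iii) by induction. Property~(i) follows by integrating~(iii) from a fixed point $(y,\alpha)$.
\end{proof}

\subsection{A cone with a null edge}
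Let $k\ge0$, and let $0=P_0<P_1<\dots<P_k$ be rational. On $V=\R^{k+2}$, with coordinates $v=(t,u)=(t_0,\dots,t_k,u)$, put
\begin{equation}\label{Q}
Q(v)=Q_0(t)+\frac{t_k^2}2+t_ku=\frac{P_k+2}4\,t_k^2+t_ku-\sum_{i<k}a_it_i^2,
\end{equation}
where $a_i=(P_{i+1}-P_i)/4$. Since all $a_i$ are positive, the signature is $(1,k+1)$. The vectors
\[
e_0=(0,\dots,0,0,1),\qquad\xi=\bigl(0,\dots,0,1,-(P_k+2)/2\bigr)
\]
satisfy $B(e_0,v)=t_k$, $B(\xi,v)=u$, $Q(e_0)=0$ and $Q(\xi)=-(P_k+2)/4$.

Let $\lambda_i^\pm=t_i\pm t_{i-1}$ and $\lambda^\epsilon=(\lambda_1^{\epsilon_1},\dots,\lambda_k^{\epsilon_k})$, and define
\[
A_y=2^{-k}\sum_\epsilon E_y(\lambda^\epsilon;\cdot),\qquad
A'_y=2^{-k}\sum_\epsilon E_y(\lambda^\epsilon,u;\cdot),\qquad
G_y^\pm=\frac{A_y'\pm A_y}2 .
\]
For each integer $M>0$, the pairs $\lambda_i^\pm$ together with $(u,Mt_k-u)$ form a box, because $Q\ge t_k^2/2$ on its cone. Call its kernel $\Psi_y^M$. As $t_k$ is a null form, the Gaussian variable attached to $t_k-u/M$ tends to $0$ when $M\to\infty$. Hence
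\begin{equation}\label{limM}
\lim_{M\to\infty}\Psi^M_y(v)=G_y^\pm(v)\qquad\text{if }\pm t_k>0 .
\end{equation}
Let $\Psi^0_y$ be the kernel on the wall $u=0$, and let $\pi$ be the projection onto that wall.

\begin{lemma}\label{est}
Fix $y_1>y_0/2$ and $T>0$. There is $c>0$ such that, uniformly for $y\ge y_1$ and locally uniformly in $y_0$,
\begin{align}
G_y^\pm(v)\,e^{-2\pi y_0Q(v)}&\ll e^{-c(|t|^2+|t_ku|)}&&\text{if }\pm t_k>0,\label{e1}\\
A_y(v)\,e^{-2\pi y_0Q(t,0)}&\ll e^{-c|t|^2}&&\text{if }|t_k|\le T,\label{e2}\\
\bigl(A_y'(v)-\sgn(u)A_y(v)\bigr)e^{-2\pi y_0Q(v)}&\ll e^{-c|v|^2}&&\text{if }|t_k|\le T.\label{e3}
\end{align}
The bound~\eqref{e1} also holds for $\Psi^M_y$, uniformly in $M$.
\end{lemma}

\begin{proof}
A line $\ell$ in the cone of $\Psi_y^M$ is spanned by a vector $(s_0,\dots,s_{k-1},1,s)$ with $|s_i|\le1$ and $s\ge0$. Let $Y\ge\frac12$ be the value of $Q$ at this vector. We may write
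\[
Q=t_k\tilde u-\sum_{i<k}a_i(t_i-s_it_k)^2,
\]
where $\tilde u-u$ is a linear form in $t$ with bounded coefficients. Then
\[
Q_\ell=\tfrac12\bigl(Yt_k^2+\tilde u^2/Y\bigr)+\sum_{i<k}a_i(t_i-s_it_k)^2 .
\]
Thus $Q_\ell\gg|t|^2$ and $Q_\ell\ge|t_k\tilde u|$. It follows that $Q_\ell\gg|t|^2+|t_ku|$, uniformly in $\ell$ and $M$. Lemma~\ref{bound} now gives the bound for $\Psi_y^M$, and~\eqref{limM} gives~\eqref{e1}.

The function $A_y$ is the convolution of $A$, in the variables $t_0,\dots,t_{k-1}$, with the probability density proportional to $\exp(-4\pi y\sum a_it_i^2)$. Since $A$ is supported where all $|t_i|\le|t_k|$, and $2y_1>y_0$, we get~\eqref{e2}.

Finally, $A_y'\to\pm A_y$ as $u\to\pm\infty$, and $\partial_uA_y'=\Psi^0_y(\pi v)\,\partial_uE_y(u;v)$ by~\eqref{grad}. Choose $y_2$ with $y_0/2<y_2<y_1$. Since $Q(v-\pi v)=-u^2/(P_k+2)$, Lemma~\ref{bound} gives
\[
\partial_uA_y'(v)\,e^{-2\pi y_0Q(v)}\ll e^{-c|v|^2}\cdot\sqrt y\,e^{-4\pi(y-y_2)u^2/(P_k+2)} .
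\]
The second factor has bounded integral over $u$. Integrate from $u$ to infinity in the direction away from $0$. Because $Q$ is linear in $u$ with the bounded slope $t_k$, this yields~\eqref{e3}. For $u=0$, average the two directions.
\end{proof}

Call a periodic function $\chi$ on $V$ \emph{admissible} if $\chi(v+e_0)=\chi(v)$ and $t_k\in\Z$ on its support. For such $\chi$, and $\im z/y_0\notin\Z$, put
\begin{equation}\label{Theta}
\Theta_\chi=\sum_{N\in\Z}\ \sum_{t_k=N}\chi(v)\,G_y^\pm(v+\alpha\xi)\,q^{Q(v)}x^u ,
\end{equation}
with the sign $+$ if $|xq^N|<1$ and the sign $-$ if $|xq^N|>1$.

\begin{prop}\label{null}
The series $\Theta_\chi$ extends to a completed form of weight $k/2+1$, index $-(P_k+2)/4$ and depth at most $k+1$. This form and its descendants have at most simple poles, located at $z\in\Z\tau+\Z$. If $\chi^\vee$ is admissible, then~\eqref{S} holds for $\Theta_\chi$ with $n=k+1$.

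Suppose in addition that $Q$ is constant modulo $1$ on the support of $\chi$, and that
\begin{equation}\label{odd}
\chi(v+\rho)=-\chi(v)\qquad\text{for all }\rho=(\pm1,\dots,\pm1,1,0).
\end{equation}
Then the depth is at most $k$.
\end{prop}

\begin{proof}
\emph{Convergence.} On a compact subset of $\Omega$ we have
\[
|q^{Q(v)}x^u|\ll e^{-2\pi y_0Q(v+\alpha\xi)+O(|u|)} .
\]
For large $|N|$ the sign in~\eqref{Theta} is that of $N+\alpha$, so these terms converge absolutely and uniformly by~\eqref{e1}. For each remaining $N$, we replace $G^\pm_y$ by $\frac12(\sgn u\pm1)A_y$. By~\eqref{e2} and~\eqref{e3}, this changes the inner sum by a series which is entire in $z$ and independent of the sign. Now $A_y$ does not depend on $u$, so the sum over $u$ is geometric with ratio $xq^N$. Both signs give the same meromorphic function, with denominator $1-xq^N$.

\emph{Transformation.} On the diagonal, with $\alpha\notin\Z$, the sign is always that of $N+\alpha$. By~\eqref{limM} and dominated convergence, $\Theta_\chi$ is there the limit of the series~\eqref{boxtheta} formed with $\Psi_y^M$. Their transformation laws do not depend on $M$, so they pass to the limit. They extend to $\alpha\in\Z$ by continuity.

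\emph{Differential.} By~\eqref{grad},
\begin{equation}\label{dG}
dG^\pm_y=\frac12\Psi_y^0(\pi v)\,dE_y(u;v)+\frac12\sum_HG_y^{\pm,H}(\pi_Hv)\,dE_y(\lambda_H;v),
\end{equation}
where $H$ runs over the walls $t_{i-1}=\pm t_i$, and $G_y^{\pm,H}$ is formed from the other pairs. On such a wall, drop the coordinate $t_{i-1}$. We obtain the space~\eqref{Q} for the sequence with $P_i$ omitted. Its distinguished vectors are $e_0$ and $\pi_H\xi$, and its kernel is $G^{\pm,H}_y$ up to an overall sign. The functions $h\mapsto\chi(s\omega+h)$ are admissible, since $t_k(\omega)=B(e_0,\omega)=0$. So we can split the sum as in Proposition~\ref{compact}, and (iii) and~(i) follow by induction on $k$.

\emph{Depth.} After $k+1$ steps we arrive at a line $\R\rho$ with $\rho$ as in~\eqref{odd}. The descendants there are multiples of
\[
\sum_{s\in\Q}\chi(v_0+s\rho)\,q^{s^2/2},\qquad B(v_0,\rho)=0,
\]
since $Q(\rho)=\frac12$. If $v=v_0+s\rho$ lies in the support of $\chi$, then $s+\frac12=Q(v+\rho)-Q(v)$ is an integer. So $2s$ is odd, and~\eqref{odd} shows that the terms $s$ and $-s$ cancel. Hence these descendants vanish.
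\end{proof}

For $T(2,2t+1)$, this last cancellation is the one used in~\cite[Remark~2.2]{MZ}.

\begin{proof}[Proof of Theorem~\ref{main}, except for the lower bound on the depth]
Let $\chi(t,u)=(-1)^{t_k}\chi_0(t)$ for $u\in\Z$, and $\chi=0$ otherwise. By Proposition~\ref{lattice} this function is admissible and satisfies~\eqref{odd}, and $Q\equiv\kappa\pmod1$ on its support. So $\widehat\Phi_K=\vartheta\eta^{-3}\Theta_\chi$ is a completed form of weight $k/2$, index $-P_k/4$ and depth at most $k$. Neither it nor its descendants have poles.

Put $\alpha=0$ and let $y\to\infty$, which may be done termwise by Lemma~\ref{est}. No $\lambda_i^\pm$ vanishes on the support of $\chi$, so $G^\pm_y\to\frac12(\sgn u\pm1)A(t)$. The limit of $\Theta_\chi$ is therefore
\[
\sum_N(-1)^Nq^{N^2/2+\kappa}\J_K(N)\Bigl(\frac1{1-xq^N}-\frac12\Bigr).
\]
The term $-\frac12$ contributes nothing, as $\J_K$ is odd. Now compare with~\eqref{PhiK}.
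\end{proof}

In one variable, a completion of depth at most $d$ is a function which transforms like a modular form and whose $\bar\tau$-derivative is a sum of terms $\widehat f\,y^{w-2}\,\overline{g}$. Here $\widehat f$ is a completion of depth at most $d-1$, and $g$ is a modular form of weight $w$.

\begin{proof}[Proof of Corollary~\ref{roots}]
For $x\ne1$, restrict $\widehat\Phi_K$ and its descendants to a point $z\in\Q$, with $\alpha=0$. The restrictions are modular on a congruence subgroup. On the diagonal, $\partial_yR$ becomes $y^{-1/2}\overline g$, with $g$ a unary theta series of weight $3/2$.

For $x=1$, apply $\mathcal D=\partial_z+(2iy)^{-1}\partial_\alpha$ at $z=\alpha=0$. This is the $z$-derivative along the diagonal, so it raises the weight by one. Moreover $\mathcal D\widehat\Phi_K\to2\pi i\,q^\kappa U_K(1;q)$ as $y\to\infty$, because $\partial_\alpha R=O(\sqrt y)$. From~(iii) we get
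\[
\partial_y\mathcal D\widehat\phi=\sum_j\bigl(\mathcal D\widehat\phi_j\,\partial_yR_j+\widehat\phi_j\,\partial_y\mathcal DR_j\bigr).
\]
On the diagonal at $z=0$ we have $\partial_y\mathcal DR=ic\sqrt a\,y^{-3/2}\sum\chi(n)\bar q^{\,an^2}$. The claim follows by induction on the depth.
\end{proof}

\section{The Vector-Valued Case}

Let $p,r\ge2$ be coprime and put $P=pr$. Consider the pairs $(a,b)$ with $0<a<p$ and $0<b<r$, where $(a,b)$ is identified with $(p-a,r-b)$. Define
\[
\psi_{a,b}(n)=\begin{cases}1,&n\equiv\pm(ar-bp)\pmod{2P},\\-1,&n\equiv\pm(ar+bp)\pmod{2P},\\0,&\text{otherwise.}\end{cases}
\]
Let $Y_{a,b}$ be the odd sequence with
\[
Y_{a,b}(N)=-\frac12\sum_{0<n<2PN}\psi_{a,b}(n)\,q^{nN/2-n^2/4P}\qquad(N\ge0).
\]
Put $\nu=0$ if $ar+bp$ is odd and $\nu=\frac12$ otherwise, and define
\[
\Phi_{a,b}(z,\tau)=\frac\vartheta{\eta^3}\sum_{N\in\Z}(-1)^Nq^{N^2/2}\,Y_{a,b}(N)\,\frac{(xq^N)^\nu}{1-xq^N}.
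\]

In Proposition~\ref{lattice} with $k=1$, put $n=P(t_1-t_0)$ and symmetrize under $n\mapsto2PN-n$. This gives $q^\kappa\J_{T(p,r)}=Y_{p-1,1}$, so that
\[
\Phi_{p-1,1}=\Phi_{T(p,r)} .
\]
For $(p,r)=(2,2t+1)$, put $\kappa_m=t-(2t+1-2m)^2/4P$. The polynomials $J_N^{(t,m)}$ of~\cite[\S5]{HL} satisfy $q^{\kappa_m}\{N\}J^{(t,m)}_N=Y_{1,m}(N)$, because $\psi_{1,m}(PN-n)=(-1)^N\psi_{1,m}(n)$. So Lemma~\ref{appell} gives
\[
\Phi_{1,m}=q^{\kappa_m}(x^{1/2}-x^{-1/2})\,U_t^{(m)}(-x;q)\qquad(1\le m\le t).
\]

\begin{theorem}\label{torus}
Let $y=\im\tau$ and $\alpha=\im z/y$. Put
\[
B_u=\sum_{N\in\Z}(-1)^Nq^{N^2/2+uN}\,Y_{a,b}(N)
\]
and
\begin{align*}
\widehat\Phi_{a,b}=\Phi_{a,b}
&+\frac12\sum_{n\in\Z}\psi_{a,b}(n)\Bigl(E\Bigl(\frac{(n+P\alpha)\sqrt y}{\sqrt P}\Bigr)-\sgn n\Bigr)q^{-n^2/4P}x^{-n/2}\\
&+\frac\vartheta{2\eta^3}\sum_{u\in\nu+\Z}\Bigl(E\Bigl(\frac{(2u-(P+2)\alpha)\sqrt y}{\sqrt{P+2}}\Bigr)-\sgn u\Bigr)B_u\,x^u .
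\end{align*}
Then
\begin{align*}
\widehat\Phi_{a,b}(z,\tau+1)&=\e\Bigl(-\frac{(ar-bp)^2}{4P}\Bigr)\,\widehat\Phi_{a,b}(z,\tau),\\
\widehat\Phi_{a,b}\Bigl(\frac z\tau,-\frac1\tau\Bigr)&=i\sqrt{-i\tau}\;\e\Bigl(-\frac{Pz^2}{4\tau}\Bigr)\sum_{(a',b')}S_{a,b}^{a',b'}\,\widehat\Phi_{a',b'}(z,\tau),
\end{align*}
where
\[
S_{a,b}^{a',b'}=\sqrt{\frac8P}\,(-1)^{1+ab'+a'b}\sin\frac{\pi aa'r}p\,\sin\frac{\pi bb'p}r .
\]
\end{theorem}

\begin{proof}
Take $k=1$ and $P_1=P$ in~\eqref{Q}. In the coordinates $N=t_1$, $n=P(t_1-t_0)$ and $u'=u+n/2$ we have
\[
Q=\frac{(N+u')^2}2-\frac{u'^2}2-\frac{n^2}{4P}.
\]
Let $\varepsilon(s)=(-1)^{s-1/2}$ for $s\in\frac12+\Z$, and $\varepsilon(s)=0$ otherwise. The function
\[
\chi_{a,b}=-\tfrac12\,\varepsilon(N+u')\,\varepsilon(u')\,\psi_{a,b}(n)
\]
equals $-\frac12(-1)^N\psi_{a,b}(n)$ for $N\in\Z$ and $u\in\nu+\Z$, and vanishes elsewhere. It is admissible and satisfies~\eqref{odd}, and $Q\equiv-(ar-bp)^2/4P\pmod1$ on its support. As in Section~4, $\vartheta\eta^{-3}\Theta_{\chi_{a,b}}$ is a completion of $\Phi_{a,b}$ of depth at most one. It satisfies the first transformation law.

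Under $\chi\mapsto\chi^\vee$ the two factors $\varepsilon$ are multiplied by $-i$ and $i$, while
\[
\psi_{a,b}^\vee(n)=\sqrt{\frac8P}\,\sin\frac{\pi an}p\,\sin\frac{\pi bn}r=\sum_{(a',b')}S_{a,b}^{a',b'}\psi_{a',b'}(n).
\]
The second law now follows from~\eqref{S} in signature $(1,2)$, since $\vartheta\eta^{-3}$ acquires the factor $-i(-i\tau)^{-1}\e(z^2/2\tau)$.

It remains to identify the completion. Its descendants do not depend on $(y,\alpha)$, so we may compute them at $y=\infty$, $\alpha=0$ and then integrate~\eqref{dG}. The descendant on the wall $n=0$ is
\[
\sum_N(-1)^Nq^{N^2/2}\frac{(xq^N)^{1/2}}{1-xq^N}=-\frac{\eta^3}\vartheta ,
\]
by the classical partial fraction expansion of $1/\vartheta$. This gives half of the sum over $n$ in the theorem. By the symmetry $t_0\mapsto-t_0$, the wall $t_0=-t_1$ gives the other half.

The wall $u=0$ gives the sum over $u$, except that the signs which cut out $B_u$ are evaluated at $\pi v$ instead of $v$. For fixed $u$ the difference is a sum over finitely many lines parallel to the vectors $\rho$. Each of these sums vanishes, as at the end of the proof of Proposition~\ref{null}.
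\end{proof}

\section{Difference Equations and the Converse}

In this section $\phi$ is a mock Jacobi form of depth $d$ which interpolates a nontrivial knot. We take $L$ and $D_1,\dots,D_r$ from Lemma~\ref{diff}.

\subsection{Arbitrary knots}
If $\phi$ interpolates $K$, then setting $z=N\tau$ in~\eqref{binom} gives
\begin{equation}\label{binomJ}
D_r\cdots D_1\J_K=0,\qquad(D_jf)(N)=f(N+L)-q^{b_j+c_jN}f(N).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{converse}(a) and (b)]
Solve the first order recurrences in~\eqref{binomJ} one after another. We see that the exponents in $\J_K(N)$ are $O(N^2)$, and that the absolute values of its coefficients have sum $O(N^r)$. This sum bounds each coefficient of $J_N=\J_K(N)/\{N\}$, and (b) follows.

Put $q=e^h$ and $w=Nh$. By the Melvin--Morton--Rozansky theorem~\cite{BG}, $\J_K(N)$ is given by an element of $\CC[[w,h]]$ whose value at $h=0$ is
\[
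f_0(w)=\frac{e^{w/2}-e^{-w/2}}{\Delta_K(e^w)},
\]
where $\Delta_K$ is the Alexander polynomial. On $\CC[[w,h]]$ the operator $D_j$ acts as $e^{Lh\partial_w}-e^{b_jh+c_jw}$. Its lowest term in $h$ is $1-e^{c_jw}$ if $c_j\ne0$, and $h(L\partial_w-b_j)$ if $c_j=0$. The composition of these lowest terms annihilates $f_0$. None of them can remove a pole at a point where $e^w$ is not a root of unity. This proves~(a).
\end{proof}

\begin{lemma}\label{alt}
If $\phi$ interpolates an alternating knot $K$, then $K$ has zero simplicial volume.
\end{lemma}

\begin{proof}
We have just seen that $D_j$ is injective on $\CC[[w,h]]$ when $c_j\neq0$. The factors with $c_j<0$ stand on the left of~\eqref{binomJ}, so they may be removed. Solving the remaining recurrences shows that the lowest degree of $J_N$ is at least $-O(N)$.

For a reduced alternating diagram with $c_-$ negative crossings, this degree is $-c_-N^2/2+O(N)$~\cite[\S2]{Le}. So the diagram is positive. By~(a), $\Delta_K$ is monic, and therefore $K$ is fibered~\cite{Mu}. Seifert's algorithm gives a surface of minimal genus, which must be the fiber. By~\cite[Theorem~1]{Fu}, the Seifert graph becomes a tree when parallel edges are identified. The Seifert graph of a positive alternating diagram is one of its checkerboard graphs. Hence $K$ is a connected sum of knots $T(2,n)$.
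\end{proof}

\subsection{Towers of sums}
The knots of zero simplicial volume are those built from the unknot by cabling and connected sum~\cite[Corollary~4.2]{Go}. For each of them we fix such a construction in which no summand is trivial and every cable of the unknot has $|r|\ge2$.

Fix $\tau\in i\R_{>0}$, so that $0<q<1$. We work with germs at $+\infty$ of sequences in $N$, and $\sigma$ now denotes the shift $N\mapsto N+1$. Let $F$ be the field of rational functions in the $q^{aN}$, $a\in\Q$, and put
\[
\T_0=\bigoplus_{a\in\Q}F\,q^{aN^2}.
\]
The sum is direct by comparison of growth rates. We also regard elements of $\T_0$ as functions of a real variable. The only periodic ones are the constants.

A \emph{tower} is a ring of germs $\T_n=\T_0[s_1,\dots,s_n]$ with $\sigma s_i-s_i\in\T_{i-1}$ and $s_i\notin\T_{i-1}$ for all $i$. The next lemma is a version of a known principle in symbolic summation~\cite{Kr,Sc}.

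\begin{lemma}\label{tower}
In a tower the $s_i$ are algebraically independent over $\T_0$, and an element which vanishes on an arithmetic progression is zero.
\end{lemma}

\begin{proof}
We show by induction that, for each $p\ge1$, a nonzero ideal $I$ of $\T_i$ which is stable under $\sigma^p$ contains $1$. For $i=0$, take a nonzero $f\in I$ with the fewest terms, scaled so that one term is $1$. Then $\sigma^pf-f$ has fewer terms. So $f$ is periodic, and $f=1$.

For the induction step, consider the polynomial ring $\T_{i-1}[S]$ with $\sigma S=S+\sigma s_i-s_i$. Let $I$ be a nonzero stable ideal in it, and let $e$ be the least degree of a nonzero element. The leading coefficients in degree $e$ form a stable ideal, so $I$ contains some $f=S^e+aS^{e-1}+\cdots$. By minimality $\sigma^pf=f$. If $e>0$, then $S+a/e$ is fixed by $\sigma^p$, and averaging gives an element $S+b$ fixed by $\sigma$. Then $s_i+b$ is constant, contrary to $s_i\notin\T_{i-1}$. So $e=0$ and $1\in I$.

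The kernel of evaluation at $S=s_i$ on a progression of difference $p$ is a proper stable ideal. It is therefore zero, which gives both assertions.
\end{proof}

Order the monomials in the $s_i$ lexicographically, with $s_n$ most significant. Leading terms are multiplicative, since $\T_0$ is a domain. The shift of a monomial is that monomial plus smaller ones. So on elements whose leading monomial is at most $\m$, taking the coefficient of $\m$ commutes with $\sigma$.

For a knot $K$ of zero volume we define integers $\mu(K)$ and $P(K)$. Both are $0$ for the unknot. They are $1$ and $pr$ for a $(p,r)$-cable, and both add under connected sum. Put
\[
g_K(n)=q^{P(K)n^2/4}\,\{n\}^{1-\mu(K)} .
\]
If $K$ is the $(p,r)$-cable of $K'$, put also
\[
h_K(n)=q^{-pr(n^2+1)/4}\bigl(q^{-rn/2}g_{K'}(pn+1)-q^{rn/2}g_{K'}(pn-1)\bigr).
\]

\begin{lemma}\label{telescope}
For even $w>0$ there is no $\varphi\in\T_0$ with
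\[
\varphi(n+w)-\varphi(n)=\sum_{i=0}^{w/2-1}h_K(n+2i+1).
\]
\end{lemma}

\begin{proof}
Given such a $\varphi$, put $\psi(n)=\varphi(n+1)-\varphi(n-1)-h_K(n)$. Then $\sum_{i<w/2}\psi(n+2i)=0$. So $\psi$ is periodic, hence constant, hence zero.

Let $\mu=\mu(K')$ and $\delta=pP(K')-r$. Since $\gcd(p,r)=1$, we have $\delta\ne0$. Taking the component of $q^{p\delta n^2/4}$ in $\psi=0$, we find $\beta\in F$ with
\begin{multline*}
q^{p\delta n/2}\beta(n+1)-q^{-p\delta n/2}\beta(n-1)\\
=q^{\delta n/2}\{pn+1\}^{1-\mu}-q^{-\delta n/2}\{pn-1\}^{1-\mu}.
\end{multline*}

Suppose that $\mu\ge2$. The real poles of the right side are $\pm1/p$, and they are distinct modulo $2$. But in each class modulo $2$ the left side has either no pole or at least two, as one sees from the extreme poles of $\beta$. This is a contradiction.

Suppose that $\mu\le1$. Then the right side is a nonzero Laurent polynomial in a root $X$ of $q^n$. The poles of $\beta$ in $X\in\CC^*$ form a finite set which is invariant under a nontrivial real dilation. So there are none, and $\beta$ is a nonzero Laurent polynomial. The exponents of $q^n$ on the left therefore span an interval of length at least $p|\delta|$. On the right the length is $|\delta|$ if $\mu=1$. If $\mu=0$, it is at most $p+|r|<p|r|=p|\delta|$. Both cases are impossible.
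\end{proof}

For even $w>0$ we define recursively when a tower is \emph{adapted} to $(K,w)$. For the unknot there is no condition. For $K'\#K''$, the tower must be adapted to $(K',w)$ and $(K'',w)$. For a $(p,r)$-cable $K$ of $K'$, it must be adapted to $(K',pw)$ and contain $\J_K(wN+c)$ for all $c\in\Z$.

\begin{prop}\label{leading}
Every tower extends to one adapted to $(K,w)$. In any adapted tower, $\J_K(wN+c)$ has leading term $\gamma\,g_K(wN+c)\,\m$, where $\gamma\in\CC^*$ and the monomial $\m$ depend on $c$ only through its parity. For a $(p,r)$-cable of $K'$, the monomial $\m$ is greater than the leading monomial of $\J_{K'}(pwN+p(c+1)+1)$.
\end{prop}

\begin{proof}
We use induction on the construction of $K$. The unknot is clear, and connected sums follow from $\J_{K'\#K''}(n)=\J_{K'}(n)\J_{K''}(n)/\{n\}$.

For a cable, let $f_c$ be the germ $q^{-prn^2/4}\J_K(n)$ with $n=wN+c$, so that $\sigma f_c=f_{c+w}$. By~\eqref{rec}, $f_{c+2}-f_c$ lies in any tower adapted to $(K',pw)$. Adjoining $f_0$ and $f_1$, if they are not yet present, gives a tower adapted to $(K,w)$.

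In any adapted tower, \eqref{rec} and the induction hypothesis show that
\begin{equation}\label{step}
f_{c+2}-f_c=\gamma'\,h_K(n+1)\,\m'+\text{smaller terms},
\end{equation}
where $\gamma'\ne0$ and $\m'$ depend only on the parity of $c$. If the leading monomial of $f_c$ were at most $\m'$, then the coefficient of $\m'$ in $f_c$ would contradict Lemma~\ref{telescope}. So it is greater than $\m'$. By~\eqref{step}, the leading term of $f_c$ depends only on the parity of $c$. Its coefficient is then fixed by $\sigma$, and so is constant.
\end{proof}

\subsection{Knots of zero volume}

\begin{prop}\label{iterated}
If $\phi$ interpolates a knot $K$ of zero volume, then $K$ is an iterated torus knot.
\end{prop}

\begin{proof}
Call a germ \emph{integral} if it satisfies a monic linear recurrence whose coefficients are Laurent polynomials in a root of $q^N$. If $f$ is integral and $a,b$ are such Laurent polynomials, then $(a\sigma+b)f$ is integral. Indeed, it lies in a finitely generated $\sigma$-stable module over a Noetherian ring. By~\eqref{binomJ}, $\J_K(2N)$ is integral.

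We claim that integrality passes from a $(p,r)$-cable $K$ to its companion $K'$. Suppose that $\J_K(2N+c)$ is integral. Put $c'=p(c+1)-1$ and
\[
f(N)=\J_{K'}(2N+c'),\qquad g=\sigma f-q^{r(2N+c'+1)/p}f .
\]
By~\eqref{rec} with $n=2N+c+1$, the germ $g(pN)$ is integral. So there is a monic operator $D$ in $\sigma^p$ such that $Dg$ vanishes at large multiples of $p$. Since $Dg$ lies in a tower, Lemma~\ref{tower} gives $Dg=0$. Hence $f$ is integral.

If $K$ is not an iterated torus knot, we descend in this way to a connected sum $K'$ for which some $\J_{K'}(2N+c)$ is integral. Its leading coefficient $g_{K'}(2N+c)$ satisfies the same recurrence, of order $e$ say. Since $\mu(K')\ge2$, the function $g_{K'}$ has exactly one real pole, at $0$. So the term $g_{K'}(2N+2e+c)$ has a pole which no other term of the recurrence has. This is a contradiction.
\end{proof}

\begin{prop}\label{slopes}
If $\phi$ interpolates an iterated torus knot $K=K_k$, then \eqref{alg} holds and $d\ge k$.
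\end{prop}

\begin{proof}
By a module we mean a finite-dimensional $F$-space with a bijective semilinear action of $\sigma$. A module of dimension one has \emph{slope} $P$ if it has a generator $f$ with $\sigma f=\gamma\,q^{PL^2N/2}f$, $\gamma\in\CC^*$. The slope is well defined, since $\sigma\beta/\beta$ has a finite nonzero limit for each $\beta\in F^*$.

Take a tower adapted to $(K,L)$. Put $c_k=0$ and $c_{i-1}=p_i(c_i+1)+1$, and let
\[
n_i=W_iLN+c_i,\qquad f_i=\J_{K_i}(n_i).
\]
Let $\M_i$ be the $F$-span of the germs $\J_{K_j}(n_j+2c)$ with $j\le i$ and $c\in\Z$, and let $\M_{-1}=0$. By Proposition~\ref{leading}, the leading monomials $\m_i$ of the $f_i$ increase strictly. Together with~\eqref{rec}, this shows that $\M_i=\M_{i-1}\oplus Ff_i$ is a module and that $\M_i/\M_{i-1}$ has slope $P_i$.

We claim that the $\M_i$ are the only submodules of $\M_k$. Let $i\ge1$ and $f\in f_i+\M_{i-1}$, and put $g=g_{K_i}(n_i)$. The element
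\[
f'=\sigma f-\frac{\sigma g}g\,f=\sigma g\cdot(\sigma-1)(f/g)
\]
lies in $\M_{i-1}$ and in the submodule generated by $f$. By~\eqref{step} and Lemma~\ref{telescope}, the coefficient of $\m_{i-1}$ in $f'$ is not zero. So $f'\notin\M_{i-2}$. By induction $f$ generates $\M_i$, which proves the claim. In particular, a semisimple subquotient of $\M_k$ has dimension at most one.

Identify $F$ with the field of rational functions in the powers of $x$ by $x=q^{LN}$. The functions $\phi_j(\cdot,\tau)$ of Lemma~\ref{diff} then span a module $\mathcal N$. Evaluation at $z=LN\tau$ maps the submodule generated by $\phi$ onto $\M_k$. So $\M_k$ is a subquotient of $\mathcal N$.

By~\eqref{tri}, the spans of the $\phi_j$ with $-4m_j\le P$ form an increasing filtration of $\mathcal N$ by submodules. Its graded piece at $P$ is a sum of one-dimensional modules of slope $P$. The induced filtration of $\M_k$ has graded pieces of the same kind, so it must be $\M_0\subset\dots\subset\M_k$. Hence $P_0<P_1<\dots<P_k$.

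Likewise, the spans of the $\phi_j$ with $d_j\le i$, for $0\le i\le d$, form a filtration with $d+1$ semisimple graded pieces. Hence $k+1\le d+1$.
\end{proof}

Lemma~\ref{alt} and Propositions~\ref{iterated} and~\ref{slopes} prove Theorem~\ref{converse}(c). Proposition~\ref{slopes} with $\phi=\Phi_K$ gives the lower bound on the depth, and this completes the proof of Theorem~\ref{main}.

\section{Concluding Remarks}

Two questions are left open.

First, we expect that the algebraic knots are the only nontrivial knots interpolated by mock Jacobi forms. We have not proved this for non-alternating knots of positive simplicial volume. By Theorem~\ref{converse}(b), it would suffice to show that the colored Jones polynomials of such a knot are not polynomially bounded on the unit circle. This asks for much less than the volume conjecture predicts.

Second, the Habiro series converges for every iterated torus knot with all $r_i>0$, algebraic or not. When~\eqref{alg} fails, the form~\eqref{Q} has at least two positive directions, and the cone cuts the sum along positive as well as negative ones. This suggests a theory which combines mock modular forms with the false modular forms of~\cite{BKMN}. By Theorem~\ref{converse}, mock Jacobi forms alone cannot describe these series.

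\appendix
\section{Examples}

For the torus knot $T(3,4)$ we have $\kappa=119/48$ and
\[
U_{T(3,4)}(x;q)=1+q+(2-x-x^{-1})q^2+(4-2x-2x^{-1})q^3+\cdots .
\]
The function $\Phi_{T(3,4)}=\Phi_{2,1}$ has weight $1/2$ and index $-3$. The completion of the vector $(\Phi_{1,1},\Phi_{2,1},\Phi_{1,2})$ transforms by the $S$-matrix of the Ising model,
\[
\frac12\begin{pmatrix}1&1&\sqrt2\\1&1&-\sqrt2\\\sqrt2&-\sqrt2&0\end{pmatrix}.
\]

The $(2,13)$-cable of the trefoil is the link of the branch $s\mapsto(s^4,s^6+s^7)$. Here $(P_1,P_2)=(24,26)$, $\kappa=35/6$ and
\[
Q=7t_2^2+t_2u-\tfrac12t_1^2-6t_0^2 .
\]
The function $\Phi_K$ has weight $1$, index $-13/2$ and depth $2$.

For the $(2,11)$-cable of the trefoil we have $(P_1,P_2)=(24,22)$ and
\[
Q=6t_2^2+t_2u+\tfrac12t_1^2-6t_0^2 .
\]
The Habiro series still converges, but no mock Jacobi form interpolates this knot.

\end{document}
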